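\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
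\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\im}{\operatorname{im}}

\begin{document}
\title{Real and symmetric slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_\R$ be a real reductive group with associated complex symmetric variety $X$. We show that the transversal slice to any spherical orbit in the real affine Grassmannian is stratified homeomorphic to the corresponding slice in the loop space of $X$. The case of the base point is a theorem of Chen and Nadler. Our homeomorphisms are functorial in the group, and they extend to maps with any number of poles, real or not. All of them come from a quarter turn in an action of $\SU(2)$ on a space of Hecke modifications located at points of $\R^3$. As applications, we describe the singularities of real spherical orbit closures at every point, and we construct a Kostant--Sekiguchi homeomorphism for every real reductive group, including those of exceptional type.
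\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Fix a connected complex reductive group $G$, a real form $G_\R$, and a maximal compact subgroup $K_c\subset G_\R$ with complexification $K$. We regard the symmetric variety $X=K\backslash G$ as a subvariety of $G$ (see Section~\ref{s:data} for notation).

The main theorem of Chen and Nadler \cite{CN1} compares two spaces of rational maps $\gamma$ on $\mathbb P^1$ with real poles and with $\gamma(\infty)=e$: the real maps to $G$, and the complex maps to $X$. It says that they are stratified homeomorphic. With one pole, this describes the real affine Grassmannian $\Gr_\R$ near its base point. A counterpart for Lie algebras is proved in \cite{CN1} for $\GL_n(\R)$, and in \cite{CN2} for the classical types. In this paper we remove the restrictions to the base point, to real poles, and to classical types.

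For a real coweight $\mu$, set
\[
\cW_\mu=\{\gamma\in G(\C(z)) \mid z^{-\mu}\gamma(z)\to e \text{ and } \gamma(z)z^{-\mu}\to e\text{ as }z\to\infty\}.
\]
Let $\cG_\mu\to\R^m$ be the family whose fiber over $(z_1,\dots,z_m)$ consists of the $\gamma\in\cW_\mu$ that are regular maps $\C\setminus\{z_1,\dots,z_m\}\to G$. Let $\cG_{\mu,\R}\subset\cG_\mu$ be the subfamily of real maps, and $\cX_\mu\subset \cG_\mu$ that of maps with values in $X$. These are stratified by the coincidences among the $z_i$ and by the spherical type of $\gamma$ at each $z_i$.

\begin{thm}[See Theorem~\ref{t:slices}]\label{i:slices}
For every real coweight $\mu$, there is a stratified homeomorphism
\[
\cG_{\mu,\R}\simeq\cX_\mu
\]
over $\R^m$. It is a real analytic isomorphism on each stratum, is equivariant for the centralizer of $\mu$ in $K_c$, and is functorial in $G$. It is the restriction of a stratified homeomorphism of $\cG_\mu$.
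\end{thm}

For $\mu=0$ this contains \cite[Theorem 1.1]{CN1}. For $m=1$, the fiber of $\cG_{\mu,\R}$ over $0$ is the transversal slice to the spherical orbit $S^\mu_\R\subset\Gr_\R$, and we obtain the following.

\begin{corollary}[See Corollary~\ref{c:local}]
Near each of its points, $\overline{S^\lambda_\R}$ is homeomorphic to an open subset of a complex algebraic variety if $\dim S^\lambda_\R$ is even, and to an open subset of the product of such a variety with $\R$ if $\dim S^\lambda_\R$ is odd.
\end{corollary}

To treat poles off the real axis we add a third coordinate. Write $\R^3=\C\times\R$, and call the last coordinate the height. A \emph{chain} is an element $\gamma\in\cW_\mu$ together with a decomposition of the corresponding Hecke modification into successive modifications, placed at points of $\R^3$ and performed from top to bottom (Definition~\ref{d:chain}). Chains form a family $\cM_\mu\to(\R^3)^m$. Over configurations in the plane $\C\times\{0\}$, a chain is simply a rational map. Over configurations in a vertical line, it is a point of a convolution variety.

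\begin{thm}[See Theorems~\ref{t:rotation} and~\ref{t:slices}]\label{i:rotation}
The action of $\SU(2)$ on $(\R^3)^m$ by rotations lifts to a continuous action on $\cM_\mu$. The lift preserves each stratum, is real analytic on it, and is functorial in $G$.

For any finite set $S\subset\C$ stable under conjugation, a quarter turn about the real axis yields a stratified homeomorphism from the space of real maps in $\cW_\mu$ with poles in $S$ to a complex ind-variety, namely that of symmetric chains placed at the points $(\operatorname{Re}c,\operatorname{Im}c)$, $c\in S$.
\end{thm}

When $S$ is real, this is Theorem~\ref{i:slices}. When $G_\R$ is compact, it identifies a based loop group with a product of affine Grassmannians, as does the Gram--Schmidt factorization of \cite{CN1} (Example~\ref{ex:compact}).

Finally, let $\fp\subset\fg$ be the $(-1)$-eigenspace of the Cartan involution. Write $\fg_\R'\subset\fg_\R$ and $\fp'\subset\fp$ for the elements with real eigenvalues in all representations of $G$.

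\begin{thm}[See Theorem~\ref{t:KS}]\label{i:KS}
For every $G_\R$ there is a $K_c\times\R_{>0}$-equivariant homeomorphism $\fg_\R'\simeq\fp'$ which takes each $G_\R$-orbit real analytically onto a $K$-orbit. On nilpotent orbits it induces the Kostant--Sekiguchi bijection. In particular, corresponding nilpotent orbits have homeomorphic closures.
\end{thm}

The proofs have two ingredients.

(1) For a general linear group, we present chains by solutions of the moment map equations of a quiver of type $A$ (Section~\ref{s:quiver}). On such solutions $\SU(2)$ acts linearly. This is the source of continuity and analyticity.

(2) To reach an arbitrary group, we show that rotation preserves invariant tensors (Section~\ref{s:mono}). A solution of the quiver equations determines a singular monopole on $\R^3$. By the maximum principle, a tensor invariant for the chain gives a parallel section, and being parallel does not depend on which direction is called vertical. For Theorem~\ref{i:KS}, a solution of Nahm's equations plays the role of the monopole.

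\subsection{Earlier work}
Hyperk\"ahler rotation was first used to compare real and symmetric orbits by Vergne \cite{V}, building on Kronheimer \cite{Kr}; see also \cite{Bi1}. These works treat one orbit at a time. Chen and Nadler \cite{CN2} rotated quiver varieties to treat orbit closures in the classical types, and ingredient (1) follows their idea. For connected $G_\R$, they proved in \cite{CN3} that the real and relative Satake categories are equivalent, using a multi-point version of Quillen's homeomorphism. The one-point slices in the loop space of $X$ are due to Chen and Yi \cite{CY}.

The relation between Hecke modifications and singular monopoles is well known \cite{KW,CH,BDG}, and the strata of one-point slices are moduli of equivariant instantons \cite{BF}. Our monad is a version of that of Kronheimer and Nakajima \cite{KN} (compare \cite{BC}). Our passage from lattices to quivers is a multi-point form of the Mirkovi\'c--Vybornov isomorphism \cite{MV} (compare \cite{H}). The fact that the Basu--Harvey--Terashima flow induces Nahm's equations is taken from Bielawski \cite{Bi2}. We prove the forms of these statements that we need. What we add is an action defined for all $G$ and continuous across strata and collisions of points, together with its consequences. We do not use the nodal degeneration of \cite{CN1}, and we do not claim that for $\mu=0$ our homeomorphism equals theirs.

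\section{Group data}\label{s:data}

\subsection{Real forms}
Let $\eta$ be the conjugation of $G$ defining $G_\R$, and let $\delta$ be a commuting conjugation whose fixed group $G_c$ is compact. Set $\theta=\delta\eta$, $K=G^\theta$, and $K_c=K\cap G_c$. We identify $X$ with the neutral component of $\{g\in G\mid\theta(g)=g^{-1}\}$. Representations of $G$ always carry a $G_c$-invariant Hermitian metric, so that $\delta(g)=(g^*)^{-1}$. Varieties are reduced and carry the classical topology.

Throughout, $\mu$ is a coweight with $\mu(S^1)\subset G_c$. We write $z^\mu=\mu(z)$, and $r^{\mu/2}=\mu(\sqrt r)$ for $r>0$. We call $\mu$ \emph{real} if $\eta(z^\mu)=\bar z^\mu$, or equivalently $\theta(z^\mu)=z^{-\mu}$. The orbits $S^\mu_\R$ of $G_\R[[z]]$ on $\Gr_\R$ are indexed by the dominant coweights of a $\delta$-stable maximal split torus, and these are real.

We define $\cW_\mu$ as in the introduction, whether or not $\mu$ is real. If $W=\bigoplus W_k$ is a faithful representation graded by $\mu$, then $\gamma\in G(\C(z))$ lies in $\cW_\mu$ if and only if its blocks $\gamma_{lk}:W_k\to W_l$ satisfy
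\begin{equation}\label{e:blocks}
\gamma_{lk}=\delta_{lk}z^k+O(z^{\min(k,l)-1})\qquad(z\to\infty).
\end{equation}

\subsection{Chains}\label{ss:chains}
For $c\in\C$, put $\cO_c=\C[[z-c]]$, $\cK_c=\C((z-c))$, and $\Gr_c=G(\cK_c)/G(\cO_c)$.

\begin{definition}\label{d:chain}
Let $S\subset\R^3=\C\times\R$ be finite. A \emph{chain} $C=(\gamma,L)$ placed at $S$ consists of $\gamma\in\cW_\mu$ and of points $L(c,t)\in\Gr_c$ for $(c,t)\notin S$. We require $L(c,t)$ to be locally constant in $t$, equal to $[e]$ for $t\gg0$, and equal to $[\gamma]$ for $t\ll0$.

Let $p=(c,\tau)\in S$, and write $L(c,\tau\pm\epsilon)=[g_\pm]$ for small $\epsilon>0$. The \emph{type} of $C$ at $p$ is the dominant coweight $\lambda_p$ with $g_+^{-1}g_-\in G(\cO_c)(z-c)^{\lambda_p}G(\cO_c)$.
\end{definition}

Note that $\gamma$ is regular away from the projection of $S$ to $\C$. If no two points of $S$ lie on a vertical line, then $\gamma$ determines $L$.

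Let $\cM_\mu\to(\R^3)^m$ be the family whose fiber over $(p_1,\dots,p_m)$ is the set of chains placed at $\{p_1,\dots,p_m\}$. To topologize it, fix a faithful representation $W$. Let $\cM_\mu^{\le d}$ be the subset where the weights of each $\lambda_p$ on $W$ are at most $d\cdot\#\{i\mid p_i=p\}$ in absolute value. Put $f=\prod(z-z_i)^d$, where $z_i$ is the projection of $p_i$. On $\cM_\mu^{\le d}$, the matrix $f\gamma$ is a polynomial of bounded degree. If $t$ is not the height of any $p_i$, then $L(\cdot,t)$ is a $\C[z]$-lattice between $fW[z]$ and $f^{-1}W[z]$, hence a point of a finite-dimensional piece of the Beilinson--Drinfeld Grassmannian. We give $\cM_\mu^{\le d}$ the coarsest topology for which the $p_i$, the coefficients of $f\gamma$, and each $L(\cdot,t)$ on its open domain are continuous. This topology is Hausdorff. It is second countable because rational $t$ suffice. We give $\cM_\mu$ the inductive limit topology. The restriction of $\cM_\mu$ to configurations on the real axis $\R\times\{0\}$ is $\cG_\mu$, with its usual topology.

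A \emph{stratum} of $\cM_\mu$ is obtained by fixing the coincidences among the $p_i$ and the types. Call an ordering $p_1,\dots,p_N$ of the distinct points \emph{admissible} if the points on each vertical line are listed from top to bottom. This is an open condition. Given such an ordering, a chain amounts to $\gamma$ together with a sequence
\begin{equation}\label{e:sequence}
[e]=L^0,\ L^1,\ \dots,\ L^N=[\gamma]\quad\text{in }G(\C(z))/G(\C[z]),
\end{equation}
where $L^s$ is a modification of $L^{s-1}$ at $z_s$ of type $\lambda_{p_s}$. The data $(z_s,L^s,\gamma)$ form a complex algebraic variety. Together with the heights, they provide real analytic charts on the stratum. Likewise, each fiber of $\cM_\mu$ is a complex ind-variety.

\subsection{Tensors}\label{ss:tensors}
A \emph{chain on $W$} is a chain for $\GL(W)$, and we then view $L(c,t)$ as an $\cO_c$-lattice in $W\otimes\cK_c$. Such chains have tensor products and duals. A vector $v\in W_0$ is \emph{invariant} for $C$ if $\gamma v=v$ and $v$ lies in every $L(c,t)$. We write $v^\flat=\langle\,\cdot\,,v\rangle\in W^\vee$.

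A chain on $W$ is \emph{positive} if all weights of its types are nonnegative, that is, if $L(c,t)\subset L(c,t')$ whenever $t<t'$. For $p=(c,\tau)$, let $T_p$ be the rank one chain placed at $p$ with $\gamma=z-c$. Any chain becomes positive after tensoring with powers of the $T_p$.

Suppose $G\subset\tilde G=\prod_j\GL(W^{(j)})$. By a \emph{$G$-tensor} we mean a $G$-invariant vector in a tensor product of copies of the $W^{(j)}$ and their duals. If $v$ is a $G$-tensor, so is $v^\flat$.

\begin{lemma}\label{l:tensors}
An element of $\tilde G$ fixing all $G$-tensors lies in $G$. An element of its Lie algebra killing them lies in $\fg$. A chain for $\tilde G$ for which they are all invariant is a chain for $G$.
\end{lemma}

\begin{proof}
As $G$ is reductive, $\tilde G/G$ is affine. Its coordinate ring is spanned by the matrix coefficients $g\mapsto\ell(gv)$ with $v$ a $G$-tensor. This gives the first two claims, and shows in the third that $\gamma$ takes values in $G$. If $L(c,t)=[g]$, then $g^{-1}v$ is integral for every $G$-tensor $v$. So $g^{-1}$ defines an $\cO_c$-point of $\tilde G/G$, which lifts to $\tilde G(\cO_c)$ by smoothness. Hence $g\in G(\cK_c)\tilde G(\cO_c)$.
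\end{proof}

\section{Monopoles}\label{s:mono}

\subsection{Rotations}
Write $r$ for the norm on $\R^3$. The Hopf map $\C^2\to\R^3$ is given by $z=xy$ and $2t=|x|^2-|y|^2$, so that $|x|^2=r+t$ and $|y|^2=r-t$. We let $q=\left(\begin{smallmatrix}a&b\\-\bar b&\bar a\end{smallmatrix}\right)\in\SU(2)$ act linearly on $(x,\bar y)$:
\begin{equation}\label{e:spinor}
x_q=ax+b\bar y,\qquad y_q=ay-b\bar x.
\end{equation}
This covers the rotation $q(z,t)=(z_q,t_q)$ of $\R^3$, where
\begin{equation}\label{e:rot}
z_q=a^2z-b^2\bar z-2abt,\qquad t_q=(|a|^2-|b|^2)t+2\operatorname{Re}(a\bar bz).
\end{equation}

Let $E$ be a Hermitian bundle on an open subset of $\R^3$, with a unitary connection $\nabla$ and a Hermitian endomorphism $\Phi$. Write $\nabla_1,\nabla_2,\nabla_3$ for the derivatives along $\operatorname{Re}z,\operatorname{Im}z,t$. A section $s$ is \emph{holomorphic} if
\[
(\nabla_1+i\nabla_2)s=0,\qquad(\nabla_3-\Phi)s=0.
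\]
It is \emph{$q$-holomorphic} if the same equations hold in the coordinates $(z_q,t_q)$. We call $E$ a \emph{monopole} if it has local $q$-holomorphic frames for every $q$. In such a frame, the $q$-holomorphic sections are the holomorphic functions of $z_q$. Sums, tensor products and duals of monopoles are monopoles, with $\Phi$ extended as a derivation.

\begin{example}[Dirac monopole]\label{ex:dirac}
Let $\cL$ be the line bundle on $\R^3\setminus\{0\}$ whose sections are the functions on $\C^2\setminus\{0\}$ with $f(ux,u^{-1}y)=uf(x,y)$ for $|u|=1$. Set
\[
\nabla=d-\frac{i}{2r}\operatorname{Im}(\bar x\,dx-\bar y\,dy),\qquad\Phi=\frac1{2r}.
\]
Then $x,\bar y$ are sections of $\cL$, and $y,\bar x$ are sections of $\cL^{-1}$. In the frame $x/|x|$, the section $x$ is $\sqrt{r+t}$ and the connection form is $(\bar z\,dz-z\,d\bar z)/(4r(r+t))$. Differentiating, we see that $x$ is holomorphic, and hence so is $y=z/x$. Since $\nabla$ and $\Phi$ are $\SU(2)$-invariant, $x_q$ and $y_q$ are $q$-holomorphic. They have no common zero, so $\cL$ is a monopole.
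\end{example}

\begin{lemma}\label{l:bochner}
A holomorphic section $s$ of a monopole satisfies $\Delta|s|^2=2|\nabla s|^2+2|\Phi s|^2$, and $\log|s|$ is subharmonic where $s\ne0$.
\end{lemma}

\begin{proof}
The operators $\nabla_1+i\nabla_2$ and $\nabla_3-\Phi$ commute. The Hermitian part of this identity reads $\nabla_1\Phi=i[\nabla_2,\nabla_3]$. It holds in every rotated coordinate system, so also $\nabla_3\Phi=i[\nabla_1,\nabla_2]$. Therefore
\[
0=(\nabla_1-i\nabla_2)(\nabla_1+i\nabla_2)s+(\nabla_3+\Phi)(\nabla_3-\Phi)s=\textstyle\sum_j\nabla_j^2s-\Phi^2s,
\]
which gives the formula. For $f=|s|^2$, it becomes $\Delta f=4|\nabla_1s|^2+4|\Phi s|^2$. Thus
$|df|^2=4|\langle\nabla_1s,s\rangle|^2+4\langle\Phi s,s\rangle^2\le f\Delta f$.
\end{proof}

\subsection{Framings}
Let $S\subset\R^3$ be finite. Let $U^q_+$ (resp.\ $U^q_-$) be the set of points from which the closed ray in the direction of increasing (resp.\ decreasing) $t_q$ misses $S$. Let $d_q$ be the distance from $z_q$ to the set $z_q(S)$.

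\begin{definition}
Let $W$ be a Hermitian space graded by $\mu$. A \emph{framed monopole} is a monopole $E$ on $\R^3\setminus S$ with, for each $q$, $q$-holomorphic frames $\psi^q_\pm:W\to E$ on $U^q_\pm$ such that:
\begin{enumerate}
\item[(M1)] $\psi^q_-=\psi^q_+\gamma_q(z_q)$ for some $\gamma_q\in\cW_\mu$;
\item[(M2)] the norms of $\psi^q_\pm\,(r\pm t_q)^{\pm\mu/2}$ and of its inverse tend to $1$ as $r\to\infty$ in the half-space $\pm t_q\ge0$;
\item[(M3)] on bounded sets, $\psi^q_+$ and its inverse are $O(d_q^{-j})$ for some $j$;
\item[(M4)] along any ray from the origin in $\{t\ge0,\ t_q\ge0\}$, we have
\[
r^{-\mu/2}(\psi^q_+)^{-1}\psi^1_+\,r^{\mu/2}\longrightarrow\nu^\mu,\qquad\nu=a+\frac{b\bar z}{r+t}.
\]
\end{enumerate}
\end{definition}

In (M4), the number $\nu=x_q/x$ is constant and nonzero on the ray. Such a ray exists for every $q$. All four conditions are preserved by tensor products, by duals, and by enlarging $S$.

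A framed monopole defines for each $q$ a chain $C_q(E)=(\gamma_q,L_q)$ placed at $qS$. Namely, choose a $q$-holomorphic frame $\psi$ near the point with $(z_q,t_q)=(c,t)$. By (M3), the function $(\psi^q_+)^{-1}\psi$ of $z_q$ and its inverse are meromorphic at $c$, and we let $L_q(c,t)$ be its class in $\Gr_c$. This construction respects tensor products and duals. We call $C_1(E)$ \emph{the chain of $E$}.

\subsection{Invariant vectors}
The next proposition is what allows us to treat all groups at once.

\begin{prop}\label{p:rigid}
Let $E$ be a framed monopole. If $v$ is invariant for $C_1(E)$ and $v^\flat$ is invariant for its dual, then $v$ is invariant for $C_q(E)$ for every $q$.
\end{prop}

\begin{proof}
Assume $v\neq0$. By invariance, $s=\psi^1_+v=\psi^1_-v$ extends to a holomorphic section on all of $\R^3\setminus S$. In the same way $v^\flat$ gives a holomorphic section $s^\vee$ of $E^\vee$. We have $s^\vee(s)=|v|^2$, so neither section vanishes.

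Since $v$ has weight zero, (M2) shows that $|s|\to|v|$ at infinity. Consider a point at small distance $\epsilon$ from $S$, and the ball of radius $\epsilon/2$ about it. The mean of $\log(1/d_1)$ over this ball is $O(\log(1/\epsilon))$. By (M3) and Lemma~\ref{l:bochner}, we get $\log|s|\le O(\log(1/\epsilon))$ at the center. So for any $\kappa>0$, the subharmonic function
\[
\log|s|-\kappa\sum_{p\in S}|\cdot-\,p|^{-1}
\]
tends to $-\infty$ at $S$. The maximum principle, with $\kappa\to0$, gives $|s|\le|v|$. Likewise $|s^\vee|\le|v|$. As $s^\vee(s)=|v|^2$, the norm $|s|$ is constant, and Lemma~\ref{l:bochner} gives $\nabla s=0$ and $\Phi s=0$.

Thus $s$ is $q$-holomorphic, and $s=\psi^q_\pm f_\pm(z_q)$ for entire functions $f_\pm$ with $f_+=\gamma_qf_-$. By (M2) on the plane $t_q=0$, the weight $k$ component of $f_\pm(z)$ is $O(|z|^{\pm k/2})$. So it vanishes if $\pm k<0$, and it is a constant $v_\pm$ if $k=0$. It follows that $z^{\mp\mu}f_\pm\to v_\pm$ at infinity. By (M1),
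\[
f_+=(\gamma_qz^{-\mu})(z^\mu f_-)\to v_-,\qquad f_-=(\gamma_q^{-1}z^{\mu})(z^{-\mu}f_+)\to v_+.
\]
By Liouville's theorem, $f_+=f_-$ is a constant of weight zero. Applying (M4) to $v$ shows that this constant is $v$. Hence $\gamma_qv=v$, and $\psi^q_+v=s$ is $q$-holomorphic on all of $\R^3\setminus S$, as required.
\end{proof}

\section{Quivers}\label{s:quiver}

\subsection{Definitions}
Let $W=\bigoplus_{k=0}^nW_k$ be a graded Hermitian space. A \emph{quiver datum} $D$ consists of points $e_k=(c_k,\tau_k)\in\R^3$ for $1\le k\le n$, a graded Hermitian space $V=\bigoplus_{0<k<n}V_k$, and maps
\[
A:V_{k-1}\to V_k,\qquad B:V_k\to V_{k-1},\qquad I:W_k\to V_k,\qquad J:V_k\to W_k.
\]
Here $V_0=V_n=0$, and on each $V_k$ with $0<k<n$ we require
\begin{align}
[A,B]+IJ&=c_{k+1}-c_k,\label{e:C}\\
[A,A^*]+[B,B^*]+II^*-J^*J&=2(\tau_{k+1}-\tau_k).\label{e:R}
\end{align}
One should picture $e_k$ as attached to the edge joining the vertices $k-1$ and $k$.

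Define $qD$ by the points $qe_k$ and the maps
\begin{equation}\label{e:qD}
(aA+bB^*,\ aB-bA^*,\ aI+bJ^*,\ aJ-bI^*).
\end{equation}
This is an action of $\SU(2)$. If $m_\C,m_\R$ are the left sides of \eqref{e:C} and \eqref{e:R}, then $q$ replaces $m_\C$ by $a^2m_\C-b^2m_\C^*-ab\,m_\R$. By \eqref{e:rot}, the two equations for $D$ are together equivalent to \eqref{e:C} for all $qD$. So $qD$ is again a quiver datum.

Put $P_k=(z-c_1)\cdots(z-c_k)$, and define $\gamma_D$ by the blocks
\begin{equation}\label{e:gamma}
(\gamma_D)_{lk}=\delta_{lk}P_k-\sum_{j=1}^{\min(k,l)}P_{j-1}\,JA^{l-j}B^{k-j}I.
\end{equation}
It is a polynomial, and it lies in $\cW_\mu$ by \eqref{e:blocks}.

\begin{lemma}\label{l:proper}
Fix $V$ and $W$. A set of quiver data is bounded if the points $e_k$ and the coefficients of $\gamma_D$ are bounded on it.
\end{lemma}

\begin{proof}
By \eqref{e:gamma}, all the maps $JA^jB^lI$ are bounded. If the lemma fails, rescaling and passing to a limit gives a datum with $(A,B,I,J)\ne0$, all $e_k=0$, and all $JA^jB^lI=0$.

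Suppose a subspace $V'\subset\ker J$ is stable under $A$ and $B$, and let $\pi$ be the orthogonal projection onto it. The trace of \eqref{e:R} against $\pi$ is
\begin{equation}\label{e:trace}
\|\pi A(1-\pi)\|^2+\|\pi B(1-\pi)\|^2+\|\pi I\|^2=0.
\end{equation}
The subspace $\sum_{j,l}A^jB^l\im I$ lies in $\ker J$ and is $A$-stable. It is also $B$-stable, because $[A,B]=-IJ$ vanishes on it. So $I=0$, and the trace of \eqref{e:R} gives $J=0$. Now $A$ and $B$ are commuting nilpotent operators, and by \eqref{e:trace} every stable subspace has a stable complement. Hence $A=B=0$, a contradiction.
\end{proof}

\subsection{From quiver data to monopoles}\label{ss:monad}

\begin{prop}\label{p:monad}
A quiver datum $D$ defines a framed monopole $E_D$ on $\R^3\setminus\{e_1,\dots,e_n\}$. Its chain $C_D$ has underlying map $\gamma_D$, and $C_q(E_D)=C_{qD}$.
\end{prop}

\begin{proof}
Let $\cL_k$ be the Dirac monopole centered at $e_k$, with its sections $x_k,y_k$. Thus $x_ky_k=z-c_k$. Set $\cR_k=(\cL_1\otimes\cdots\otimes\cL_k)^{-1}$ and
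\[
\cV=\bigoplus_kV_k\otimes\cR_k,\qquad
\cF=\bigoplus_kV_k\otimes\cR_{k-1}\ \oplus\ \bigoplus_kV_k\otimes\cR_{k+1}\ \oplus\ \bigoplus_kW_k\otimes\cR_k.
\]
Define $\alpha:\cV\to\cF$ and $\beta:\cF\to\cV$ by
\[
\alpha v=(\sX v,\sY v,Jv),\qquad\beta(u_1,u_2,w)=-\sY'u_1+\sX'u_2+Iw,
\]
where
\begin{align*}
(\sX v)_k&=x_kv_k-Av_{k-1},&(\sY v)_k&=y_{k+1}v_k-Bv_{k+1},\\
(\sX'u)_k&=x_{k+1}u_k-Au_{k-1},&(\sY'u)_k&=y_ku_k-Bu_{k+1}.
\end{align*}
These maps are holomorphic. On $V_k$ we have $\beta\alpha=[A,B]+IJ+c_k-c_{k+1}=0$. By triangularity, $\sX,\sX'$ are invertible where all $x_k\ne0$, which is on $U^1_+$. Similarly $\sY,\sY'$ are invertible on $U^1_-$.

Form $\alpha_q,\beta_q$ in the same way from $qD$ and the sections $(x_k)_q,(y_k)_q$. They are $q$-holomorphic, and $\beta_q\alpha_q=0$. From \eqref{e:spinor} and \eqref{e:qD},
\[
\alpha_q=a\alpha-b\beta^*,\qquad\beta_q=a\beta+b\alpha^*.
\]
Hence $\alpha^*\alpha=\beta\beta^*=\alpha_q^*\alpha_q=\beta_q\beta_q^*$. Every point other than the $e_k$ lies in some $U^q_+$, so this operator is invertible there. Consequently
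\[
E_D=\ker\beta\cap\ker\alpha^*=\ker\beta_q\cap\ker\alpha_q^*\simeq\ker\beta_q/\im\alpha_q
\]
is a vector bundle. Let $\Pi:\cF\to E_D$ be the orthogonal projection, and equip $E_D$ with $\Pi\nabla$ and $\Pi\Phi$. If $f$ is a $q$-holomorphic section of $\ker\beta_q$, then $\Pi f=f-\alpha_qg$ for a smooth section $g$. Since $\alpha_q$ is $q$-holomorphic and $\Pi\alpha_q=0$, the section $\Pi f$ of $E_D$ is $q$-holomorphic. So $E_D$ is a monopole.

Define isomorphisms $\chi_\pm:\bigoplus W_k\otimes\cR_k\to E_D$ on $U^1_\pm$ by
\begin{align*}
\chi_+w&=\Pi(0,-\sX'^{-1}Iw,w),&\chi_+^{-1}(u_1,u_2,w)&=w-J\sX^{-1}u_1,\\
\chi_-w&=\Pi(\sY'^{-1}Iw,0,w),&\chi_-^{-1}(u_1,u_2,w)&=w-J\sY^{-1}u_2.
\end{align*}
The formulas on the right vanish on $\im\alpha$, which shows that they are the inverses. Let $x^\mu$ and $y^\mu$ act on $W_k$ by $x_1\cdots x_k$ and $y_1\cdots y_k$. Set $\psi^1_+=\chi_+x^{-\mu}$ and $\psi^1_-=\chi_-y^\mu$, and define $\chi^q_\pm,\psi^q_\pm$ likewise from $\alpha_q,\beta_q$. Then
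\begin{equation}\label{e:scatter}
(\psi^1_+)^{-1}\psi^1_-=x^\mu(1-J\sX^{-1}\sY'^{-1}I)y^\mu.
\end{equation}
The block of $\sY'^{-1}$ from $V_k$ to $V_j$, for $j\le k$, is $B^{k-j}/(y_j\cdots y_k)$. The block of $\sX^{-1}$ from $V_j$ to $V_l$, for $j\le l$, is $A^{l-j}/(x_j\cdots x_l)$. So \eqref{e:scatter} equals $\gamma_D$. The same computation gives $\gamma_q=\gamma_{qD}$, proving (M1). Condition (M3) follows from $|x_k|^{-1}=|y_k|/|z-c_k|$ and its rotated versions.

As $r\to\infty$ in $t\ge0$, we have $|x_k|^2/(r+t)\to1$, so $\sX^{-1}$ and $\sX'^{-1}$ tend to zero. Thus $f=(0,-\sX'^{-1}Iw,w)$ satisfies $f=(0,0,w)+o(|w|)$, while the formula for $\chi_+^{-1}$ gives $|w|\le(1+o(1))|\Pi f|$. Therefore $\chi_+w=(0,0,w)+o(|w|)$. The same holds for each $\chi^q_\pm$ in its half-space, and (M2) follows. Finally, along a ray as in (M4), we have $(\chi^q_+)^{-1}\chi_+\to1$ and $(x_k)_q/x_k\to\nu$ for every $k$. Since $x^\mu r^{-\mu/2}$ and its inverse are bounded there, (M4) follows.

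The identity $C_q(E_D)=C_{qD}$ holds by construction and the equivariance of $\cL$.
\end{proof}

The lattices of $C_D$ have an algebraic description. For $\Sigma\subset\{1,\dots,n\}$, substitute
\[
(x_k,y_k)=(z-c_k,1)\ \text{ for }k\in\Sigma,\qquad(x_k,y_k)=(1,z-c_k)\ \text{ for }k\notin\Sigma.
\]
Then $\alpha,\beta$ become maps of free $\C[z]$-modules. Put
\begin{equation}\label{e:lattice}
\Gamma^\Sigma=\{x^\mu(w-J\sX^{-1}u_1)\mid(u_1,u_2,w)\in\ker\beta\}\subset W\otimes\C(z).
\end{equation}
Suppose $\Sigma$ contains all $k$ with $e_k$ directly above $(c,t)$, and no $k$ with $e_k$ directly below. Near $(c,t)$, the substitution amounts to trivializing $\cL_k$ by $y_k^{-1}$ or by $x_k$. So $\alpha$ is injective and $\beta$ is surjective at $z=c$, and $L(c,t)$ is the completion of $\Gamma^\Sigma$ at $c$.

Among solutions of \eqref{e:C}, consider the Zariski open set where $\alpha$ and $\beta$ have full rank for all $z$; only $z=c_k$ needs to be tested. There $\ker\beta/\im\alpha$ is an algebraic family of vector bundles on $\C$, trivialized away from the $c_k$. So $\Gamma^\Sigma$ is a morphism to the Beilinson--Drinfeld Grassmannian.

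\begin{lemma}\label{l:cont}
The chain $C_D$ is positive and depends continuously on $D$. In a real analytic family of data for which $C_D$ stays in one stratum, it depends real analytically on $D$.
\end{lemma}

\begin{proof}
If $t$ differs from all $\tau_k$, then $L(\cdot,t)=\Gamma^\Sigma$ for $\Sigma=\{k\mid\tau_k>t\}$. Similarly, $L^s$ in \eqref{e:sequence} is $\Gamma^\Sigma$ for $\Sigma=\{k\mid e_k\in\{p_1,\dots,p_s\}\}$. This gives continuity and analyticity. For a dense set of $q$, no two distinct points $qe_k$ lie on a vertical line, and then $C_{qD}$ is positive because $\gamma_{qD}$ is a polynomial. Inclusions of lattices persist in the limit $q\to1$.
\end{proof}

\subsection{From chains to quiver data}

\begin{prop}\label{p:realize}
Let $C=(\gamma,L)$ be a positive chain on $W$, placed at distinct points $p_1,\dots,p_N$ of weakly decreasing height. Let $n_s\ge1$ be an upper bound for the weights of $\lambda_{p_s}$. Then $C=C_D$ for a quiver datum $D$ with $\dim V_k\le k\dim W$, whose sequence $e_1,\dots,e_n$ lists $p_1$ with multiplicity $n_1$, then $p_2$ with multiplicity $n_2$, and so on. Moreover $D$ can be chosen to vary real analytically as $C$ moves in a small open subset of its stratum.
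\end{prop}

\begin{proof}
Since $\gamma$ and $P_n\gamma^{-1}$ are polynomials, the weights of $\mu$ lie in $[0,n]$. Let $L^s$ be as in \eqref{e:sequence}, let $k_s=n_1+\dots+n_s$, and set
\[
\Gamma_k=L^s+(z-z_s)^{k-k_{s-1}}L^{s-1}\qquad(k_{s-1}\le k\le k_s).
\]
Then $\Gamma_{k_s}=L^s$. In particular $\Gamma_0=W[z]$ and $\Gamma_n=\gamma W[z]$, and we have
\begin{equation}\label{e:nest}
(z-c_k)\Gamma_{k-1}\subset\Gamma_k\subset\Gamma_{k-1}.
\end{equation}

\emph{Step 1: the complex equation.} Let $N_k\subset W[z]$ consist of the polynomials whose $W_j$-component has degree less than $\min(j,k)$ for every $j$. Let $M_k$ be the matrix equal to $\gamma$ on $W_{\le k}$ and to $P_k$ on $W_{>k}$. By \eqref{e:blocks}, $z^{-\min(\mu,k)}M_k\to1$ at infinity. So $N_k$ consists of the polynomials $v$ with $M_k^{-1}v\to0$, and $W[z]=M_kW[z]\oplus N_k$. By \eqref{e:nest}, $M_kW[z]\subset\Gamma_k$. Therefore
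\[
\Gamma_k=M_kW[z]\oplus V_k,\qquad V_k:=\Gamma_k\cap N_k.
\]
Note that $V_0=V_n=0$. For $v\in V_k$, let $\omega(v)\in W_{\ge k}$ be the coefficient of $z^{k-1}$, and let $\omega'(v)=\lim_{z\to\infty}z\cdot z^{-\mu}v\in W_{\le k}$. These have the same $W_k$-component, which we call $Jv$. For $v\in V_k$ and $w\in W_k$, define
\begin{equation}\label{e:maps}
Av=(z-c_{k+1})v-\gamma\,\omega'(v),\qquad Bv=v-P_{k-1}\omega(v),\qquad Iw=P_kw-\gamma w.
\end{equation}
By \eqref{e:blocks} and \eqref{e:nest}, these lie in $V_{k+1}$, $V_{k-1}$ and $V_k$. Comparing leading terms gives $\omega(Av)=\omega(v)-Jv$ and $\omega'(Bv)=\omega'(v)-Jv$. Hence
\begin{align}
BAv&=(z-c_{k+1})v-\gamma\,\omega'(v)-P_k(\omega(v)-Jv),\label{e:BA}\\
ABv&=(z-c_k)v-P_k\omega(v)-\gamma(\omega'(v)-Jv).\notag
\end{align}
Subtracting gives \eqref{e:C}. Iterating $v=P_{k-1}\omega(v)+Bv$ and $\omega(v)=Jv+\omega(Av)$ gives
\begin{equation}\label{e:recover}
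v=\sum_{j=1}^k\sum_{l\ge j}P_{j-1}\,JA^{l-j}B^{k-j}v\qquad(v\in V_k).
\end{equation}
For $v=Iw$, this says that \eqref{e:gamma} equals $\gamma$.

\emph{Step 2: the lattices.} We claim that $\Gamma^\Sigma=\Gamma_k$ for $\Sigma=\{1,\dots,k\}$. Here $x_j=1$ for $j>k$, and $y_j=1$ for $j\le k$. So modulo $\im\alpha$, any element of $\ker\beta$ has $u_1$ supported in degrees $\le k$ and $u_2$ in degrees $\ge k$. For such triples, the equation $\beta(u_1,u_2,w)=0$ determines everything from $w$ and $v=u_{2,k}$, which are arbitrary. We compute the image in \eqref{e:lattice} in three cases.
\begin{itemize}
\item If $v=0$ and $w\in W_{\le k}$, then $u_2=0$, and the image is $\gamma w$ by \eqref{e:scatter}.
\item If $v=0$ and $w\in W_{>k}$, then $u_1=0$, and the image is $P_kw$.
\item If $w=0$ and $v\in V_k$, then $u_{1,j}=B^{k-j}v$, and the image is $-v$ by \eqref{e:recover}.
\end{itemize}
These images generate $\Gamma_k$, proving the claim.

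\emph{Step 3: stability.} Let $V'\subset V$ be a graded subspace stable under $A$ and $B$, and put $\zeta_k=2(\tau_k-\tau_{k+1})\ge0$. We claim:
\begin{enumerate}
\item[(a)] if $V'\subset\ker J$, then $V'=0$;
\item[(b)] if $V'\supset\im I$, and $V'_k=V_k$ whenever $\zeta_k>0$, then $V'=V$.
\end{enumerate}
Claim (a) follows from \eqref{e:recover}. For (b), put $\Gamma'_k=M_kW[z]\oplus V'_k$. This is a $\C[z]$-module by \eqref{e:BA}. The matrix $M_k$ equals $M_{k-1}$ on $W_{<k}$, equals $(z-c_k)M_{k-1}-I$ on $W_k$, and equals $(z-c_k)M_{k-1}$ on $W_{>k}$. Together with \eqref{e:maps}, this shows that the $\Gamma'_k$ satisfy \eqref{e:nest}.

Let $j<l$ be consecutive elements of $\{0,n\}\cup\{k\mid\zeta_k>0\}$. The points $e_{j+1},\dots,e_l$ have equal height, so distinct ones have distinct projections to $\C$. Localizing at each point of $\C$, we find $\Gamma_k=\Gamma_l+(P_k/P_j)\Gamma_j$ for $j\le k\le l$. Since $\Gamma'_j=\Gamma_j$ and $\Gamma'_l=\Gamma_l$, the inclusions \eqref{e:nest} force $\Gamma'_k\supset\Gamma_k$. This proves (b).

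\emph{Step 4: the real equation.} We use the Kempf--Ness argument, as in \cite{Ki}. Choose metrics on the $V_k$, write $D=(A,B,I,J)$, and consider on $\prod\GL(V_k)$ the function
\[
F(g)=\|(gAg^{-1},gBg^{-1},gI,Jg^{-1})\|^2+\sum_k\zeta_k\log\det(g_k^*g_k).
\]
It is invariant under left multiplication by unitary elements. Its critical points are the $g$ for which $gD$ satisfies \eqref{e:R}. For a graded Hermitian $\xi\ne0$, the function $F(e^{s\xi})$ is convex in $s$. We show that it tends to $+\infty$ as $s\to+\infty$.

The first term is either bounded or grows exponentially, so assume it is bounded. Let $V^{<0}$ and $V^{\le0}$ be the sums of the negative and the nonpositive eigenspaces of $\xi$. Boundedness implies that both are stable under $A$ and $B$, that $V^{<0}\subset\ker J$, and that $\im I\subset V^{\le0}$. By (a), $\xi\ge0$. By (b), $\xi_k\ne0$ for some $k$ with $\zeta_k>0$. So the second term tends to $+\infty$.

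By convexity and compactness of the unit sphere of $\xi$, the function $F$ attains its minimum, say at $g_0$. Then $g_0D$ is a quiver datum, and its chain is $C$ by Steps 1 and 2.

\emph{Step 5: parameters.} When $C$ moves slightly in its stratum, the ordering of the $p_s$ stays admissible, which is all that Steps 1 and 2 need. The colength of $\Gamma_k$ in $W[z]$ depends only on the types. So $\Gamma_k$, the kernel $V_k$ of the surjection $N_k\to W[z]/\Gamma_k$, and the maps \eqref{e:maps} vary algebraically in the chart \eqref{e:sequence}. The Hessian of $\xi\mapsto F(e^\xi g_0)$ at $0$ is $4\|\xi\cdot g_0D\|^2$. If this vanishes, then $\im\xi$ is stable and killed by $J$ for the datum $g_0D$, so $\xi=0$ by (a). By the implicit function theorem, the critical point varies real analytically with the maps and the heights.
\end{proof}

\section{Rotation of chains}\label{s:rotation}

\subsection{The action}

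\begin{thm}\label{t:rotation}
There is a continuous action of $\SU(2)$ on $\cM_\mu$, covering its action on $(\R^3)^m$, such that:
\begin{enumerate}
\item it preserves each stratum and is real analytic on it;
\item it commutes with the maps $\cM_\mu\to\cM_{f\circ\mu}$ induced by homomorphisms $f:G\to G'$ with $f(G_c)\subset G'_c$;
\item for $G=\GL(W)$, we have $qC_D=C_{qD}$ for every quiver datum $D$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{General linear groups.} A chain $C$ on $W$ is the tensor product of a positive chain with powers of the duals $T_p^{-1}$. By Propositions~\ref{p:monad} and~\ref{p:realize}, it is therefore the chain of a framed monopole $E$. Set $qC=C_q(E)$.

If $E'$ is another choice, apply Proposition~\ref{p:rigid} to $E'\otimes E^\vee$ and $v=\mathrm{id}_W$, for which $v^\flat$ is the trace. We obtain $\gamma_q=\gamma'_q$ and $L_q\subset L'_q$. By symmetry $L_q=L'_q$, so $qC$ is well defined. By construction, rotation respects tensor products and duals, and (3) holds. The chain $T_p$ comes from the datum with $n=1$ and $W=W_1=\C$, so $qT_p=T_{qp}$. Since $D\mapsto qD$ is an action, so is $C\mapsto qC$.

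By Lemma~\ref{l:cont}, rotation preserves positivity. Tensoring with powers of the $T_p$, we see that it cannot decrease the smallest weight of the type at any point. Applying $q^{-1}$ shows that this weight is preserved.

\emph{Arbitrary groups.} Let $C$ be a chain for $G$. Let $\rho$ be a faithful representation and $\rho'$ any representation, and embed $G$ by $(\rho,\rho')$. Every $G$-tensor is invariant for the chain induced by $C$. By Proposition~\ref{p:rigid} and Lemma~\ref{l:tensors}, the pair $(q\rho(C),q\rho'(C))$ comes from a chain for $G$. This chain is determined by its first component, and we call it $qC$. Thus $\rho'(qC)=q\rho'(C)$ for all $\rho'$, which gives an action satisfying (2). A dominant coweight is determined by its smallest weights in all representations. So the action preserves types, and hence preserves the strata and the sets $\cM_\mu^{\le d}$.

\emph{Regularity.} It suffices to treat $\GL(W)$. Analyticity on strata follows, after tensoring with powers of the $T_p$, from the last assertion of Proposition~\ref{p:realize} and from Lemma~\ref{l:cont}.

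For continuity, let $C_j\to C$ in $\cM_\mu^{\le d}$ with $d\ge 1$, and let $q_j\to q$. Tensor with $\bigotimes_{i=1}^mT_{p_i}^d$ to make the chains positive. Write $C_j=C_{D_j}$ as in Proposition~\ref{p:realize}, with $2d$ of the points $e_k$ assigned to each index $i$. After passing to a subsequence, this assignment and the graded Hermitian space $V$ do not depend on $j$. By Lemma~\ref{l:proper}, a further subsequence of the $D_j$ converges to some $D$. By Lemma~\ref{l:cont}, we have $C_D=C$, and along this subsequence
\[
q_jC_j=C_{q_jD_j}\to C_{qD}=qC.
\]
The argument applies to any subsequence of the original sequence, so $q_jC_j\to qC$.
\end{proof}

\subsection{Symmetry}
A conjugation $\sigma$ of $G$ acts on loops by $\sigma(g)(z)=\sigma(g(\bar z))$, and so maps $\Gr_{\bar c}$ to $\Gr_c$. For a chain $C=(\gamma,L)$, define three new chains:
\begin{align*}
\eta C&=\big(\eta(\gamma),\ (c,t)\mapsto\eta(L(\bar c,t))\big),\\
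\iota C&=\big(\theta(\gamma)^{-1},\ (c,t)\mapsto\theta(\gamma^{-1}L(c,-t))\big),\\
C^*&=\big(\delta(\gamma)^{-1},\ (c,t)\mapsto\delta(\gamma^{-1}L(\bar c,-t))\big).
\end{align*}
From now on $\mu$ is real. Then these are continuous involutions of $\cM_\mu$, covering the maps that send $(z,t)$ to $(\bar z,t)$, $(z,-t)$ and $(\bar z,-t)$ respectively. We have $\iota C=(\eta C)^*$. The involution $\iota$ is complex algebraic on fibers.

Let $q_\phi\in\SU(2)$ have entries $a=\cos(\phi/2)$ and $b=i\sin(\phi/2)$. It acts on $\R^3$ by a rotation about the real axis. Put
\[
R_\phi=\Ad\big(\mu(e^{-i\phi/2})\big)\circ q_\phi.
\]
The two factors commute by Theorem~\ref{t:rotation}(2), so $R_\phi$ is a one-parameter group of homeomorphisms of $\cM_\mu$.

\begin{prop}\label{p:symmetry}
We have $R_\pi C=C^*$ and $\eta R_\phi=R_{-\phi}\eta$.
\end{prop}

\begin{proof}
The element $q_\pi$ sends $(A,B,I,J)$ to $(iB^*,-iA^*,iJ^*,-iI^*)$, and $c_k$ to $\bar c_k$. So it sends $JA^{l-j}B^{k-j}I$ to $i^{l-k}(JA^{k-j}B^{l-j}I)^*$. By \eqref{e:gamma}, it sends $\gamma_D(z)$ to $\mu(i)\gamma_D(\bar z)^*\mu(i)^{-1}$. Using a faithful representation and tensoring with the $T_p$, we conclude that $R_\pi C$ and $C^*$ always have the same underlying map. They are therefore equal when no two distinct points lie on a vertical line. Any $C$ is a limit of chains $qC$ with this property, so the first identity follows by continuity.

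By \eqref{e:gamma} and \eqref{e:lattice}, the chain of the complex conjugate of a quiver datum is the complex conjugate chain. Also $\overline{qD}=\bar q\,\bar D$. So $\overline{qC}=\bar q\,\bar C$ for chains on Hermitian spaces. Let $\rho$ be a faithful representation of $G$, and let $\rho'=\overline{\rho\circ\eta}$, which is again a holomorphic representation. Then
\[
\rho(\eta(qC))=\overline{q\rho'(C)}=\bar q\,\overline{\rho'(C)}=\rho(\bar q\,\eta C).
\]
Since $\bar q_\phi=q_{-\phi}$ and $\mu$ is real, the second identity follows.
\end{proof}

\section{Stratified homeomorphisms}

\subsection{Real and symmetric slices}
Set $\Psi=R_{\pi/2}$. By \eqref{e:rot}, it covers the rotation $(z,t)\mapsto(\operatorname{Re}z-it,\operatorname{Im}z)$.

For a finite set $S\subset\C$ stable under conjugation, let $\cG_{\mu,\R}(S)$ be the space of $\gamma\in\cW_\mu$ that are regular on $\C\setminus S$ and satisfy $\eta(\gamma)=\gamma$. Let $\cX_\mu(S)$ be the space of \emph{symmetric chains}, meaning chains with $\iota C=C$, placed at $\{(\operatorname{Re}c,\operatorname{Im}c)\mid c\in S\}$. It is a complex ind-variety.

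\begin{thm}\label{t:slices}
The homeomorphism $\Psi$ of $\cM_\mu$ satisfies $\Psi\eta\Psi^{-1}=\iota$. It restricts to stratified homeomorphisms
\[
\cG_{\mu,\R}(S)\simeq\cX_\mu(S)\quad\text{for all }S=\bar S,\qquad\qquad\cG_{\mu,\R}\simeq\cX_\mu\quad\text{over }\R^m.
\]
These are real analytic isomorphisms on strata, are equivariant for the centralizer of $\mu$ in $K_c$, and are functorial for homomorphisms intertwining $\eta$ and $\theta$.
\end{thm}

\begin{proof}
By Proposition~\ref{p:symmetry}, $\Psi\eta\Psi^{-1}=R_\pi\eta=\iota$. So $\Psi$ takes the chains fixed by $\eta$ onto those fixed by $\iota$. Applied to chains placed at $S\times\{0\}$, this gives the first homeomorphism.

The rotation fixes the real axis, so $\Psi$ preserves $\cG_\mu$ and its projection to $\R^m$. The fixed locus of $\eta$ in $\cG_\mu$ is $\cG_{\mu,\R}$. The fixed locus of $\iota$ consists of the maps with values in $\{g\mid\theta(g)=g^{-1}\}$, and we must check that such a map $\gamma$ lands in the neutral component $X$. For $z>0$, the transformation $g\mapsto z^{-\mu/2}gz^{-\mu/2}$ preserves each component. By \eqref{e:blocks}, $z^{-\mu/2}\gamma(z)z^{-\mu/2}\to e$ as $z\to+\infty$. Since the domain of $\gamma$ is connected, its image lies in $X$.

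The remaining assertions follow from Theorem~\ref{t:rotation}. Equivariance is functoriality for inner automorphisms.
\end{proof}

Since all the homeomorphisms $\cG_{\mu,\R}(S)\simeq\cX_\mu(S)$ are restrictions of $\Psi$, they vary continuously with $S$. This includes the collision of two conjugate points on the real axis.

\begin{example}[Compact groups]\label{ex:compact}
Let $G_\R=G_c$, so that $\theta=\mathrm{id}$ and $\mu=0$. A symmetric chain has $\gamma^2=e$, hence $\gamma=e$, and it satisfies $L(c,t)=L(c,-t)$. It is freely determined by the values of $L$ just below the points of positive height. Thus the group of based rational maps $\mathbb P^1(\R)\to G_c$ with poles in $S$ is homeomorphic to a product of affine Grassmannians, one for each point of $S$ in the upper half-plane. Compare \cite[Section 3]{CN1}.
\end{example}

Let $\cX^\lambda_\mu\subset\cX_\mu(\{0\})$ be the stratum of type $\lambda$. Its closure $\overline{\cX^\lambda_\mu}$ is a complex affine variety.

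\begin{corollary}\label{c:local}
Every point of $S^\mu_\R\cap\overline{S^\lambda_\R}$ has an open neighborhood in $\overline{S^\lambda_\R}$ that is stratified homeomorphic to $\R^d\times\overline{\cX^\lambda_\mu}$, where $d=\dim S^\mu_\R$. Moreover $d\equiv\dim S^\lambda_\R\pmod2$.
\end{corollary}

\begin{proof}
By homogeneity we may take the point to be $[z^\mu]$. Let $G^-$ be the kernel of evaluation at $\infty$ on $G[z^{-1}]$, and put $G^-_\mu=z^\mu G^-z^{-\mu}$. We use the standard product decomposition of the big cell: the map
\[
(G^-_\mu\cap G[z])\times(G^-_\mu\cap G^-)z^\mu\to\Gr_0,\qquad(u,\gamma)\mapsto[u\gamma],
\]
is an open embedding. It is defined over $\R$. The first factor is a unipotent group of dimension $d$ which preserves the spherical orbits. The second factor consists of the $\gamma\in\cW_\mu$ regular on $\C\setminus\{0\}$. So $[z^\mu]$ has a neighborhood $\R^d\times\cG_{\mu,\R}(\{0\})$ in $\Gr_\R$, and we apply Theorem~\ref{t:slices}.

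Finally, $\dim S^\lambda_\R-d$ is the pairing of $\lambda-\mu$ with the sum of the positive roots. It is even because $\lambda-\mu$ lies in the coroot lattice.
\end{proof}

\subsection{Kostant--Sekiguchi homeomorphism in all types}
Let $\fg'\subset\fg$ be the set of elements with real eigenvalues in one, and hence every, faithful representation.

First take $G=\GL_n$ with its split real form, $W=\C^n$, and $z^\mu=z\cdot\mathrm{id}$. The polynomials in $\cW_\mu$ are the matrices $z-x$. For $x\in\fg'$ we regard $z-x$ as a positive chain, placed at the eigenvalues of $x$ listed in increasing order. Its types record the Jordan form of $x$. So the formula
\[
R_\phi(z-x)=z-r_\phi(x)
\]
defines a continuous one-parameter group $r_\phi$ acting on $\mathfrak{gl}(W)'$. It preserves each conjugacy class and is real analytic on it. By Proposition~\ref{p:symmetry}, $r_\pi x=x^*$ and $\overline{r_\phi x}=r_{-\phi}\bar x$.

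Choose a quiver datum for $z-x$, with points $e_k=(c_k,0)$ on the real axis. Write $A_k:V_{k-1}\to V_k$ and $B_k:V_k\to V_{k-1}$ for its maps. Since $W=W_1$, we may rename $V_0=W$, $A_1=I$ and $B_1=J$. Put
\begin{align*}
Z_k^+&=c_k+A_kB_k,&H_k^+&=A_kA_k^*-B_k^*B_k&&\text{on }V_k,\\
Z_k^-&=c_k+B_kA_k,&H_k^-&=A_k^*A_k-B_kB_k^*&&\text{on }V_{k-1}.
\end{align*}
Equations \eqref{e:C} and \eqref{e:R} say that
\begin{equation}\label{e:match}
(Z^+_k,H^+_k)=(Z^-_{k+1},H^-_{k+1})
\end{equation}
at each interior vertex, and \eqref{e:gamma} says that $x=Z^-_1$. With $H=H_1^-$, formula \eqref{e:qD} gives
\begin{equation}\label{e:r}
r_\phi x=\cos^2(\phi/2)\,x+\sin^2(\phi/2)\,x^*-\tfrac i2\sin\phi\,H.
\end{equation}
In particular $H=H(x)$ depends only on $x$. Rescaling the datum shows that $H(sx)=sH(x)$ for $s>0$.

\begin{lemma}\label{l:nahm}
The solution of Nahm's equations
\begin{equation}\label{e:nahm}
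\dot Z=[H,Z],\qquad\dot H=2[Z,Z^*]
\end{equation}
with initial value $(x,H(x))$ exists on $[0,\infty)$, and $H$ is square integrable there.
\end{lemma}

\begin{proof}
Let each pair $(A_k,B_k)$ evolve by the Basu--Harvey--Terashima flow
\[
\dot A_k=H^+_kA_k-A_kH^-_k,\qquad\dot B_k=H^-_kB_k-B_kH^+_k.
\]
Dropping the index, this reads $\dot A=ABB^*-B^*BA$ and $\dot B=A^*AB-BAA^*$. As observed in \cite[Section 2]{Bi2}, direct differentiation shows that both $(Z_k^+,H_k^+)$ and $(Z_k^-,H_k^-)$ solve \eqref{e:nahm}. By uniqueness of solutions, \eqref{e:match} persists along the flow. The last $H_k^+$ acts on the zero space, so
\[
\frac d{ds}\sum_k\big(\|A_k\|^2+\|B_k\|^2\big)=2\sum_k\big(\|H^+_k\|^2-\|H^-_k\|^2\big)=-2\|H^-_1\|^2.
\]
Thus the flow stays bounded, exists for all $s\ge0$, and has $H_1^-$ square integrable.
\end{proof}

The following is the analogue of Proposition~\ref{p:rigid}.

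\begin{prop}\label{p:lie}
Let $G\subset\prod_j\GL(W^{(j)})$, and let $x=(x^{(j)})\in\fg'$. Then $(H(x^{(j)}))_j$ lies in $\fg$.
\end{prop}

\begin{proof}
Let $v_0$ be a $G$-tensor. The Lie algebra acts on tensors compatibly with adjoints. So the solutions of Lemma~\ref{l:nahm} induce a solution $(Z,H)$ of \eqref{e:nahm} on the tensor space containing $v_0$, with $H$ square integrable. Since $x$ and $x^*$ lie in $\fg$, we have $Z(0)v_0=Z(0)^*v_0=0$.

Solve $\dot v=Hv$ with $v(0)=v_0$. Then $Zv$ solves the same equation, so it vanishes identically. For $f=|v|^2$ we get
\[
\dot f=2\langle Hv,v\rangle,\qquad\ddot f=4|Hv|^2+4|Z^*v|^2,
\]
so $\log f$ is convex. Its derivative is nondecreasing and square integrable, hence nonpositive. Thus $|v|\le|v_0|$.

The pair $(Z^*,-H)$ also solves \eqref{e:nahm}. So the solution of $\dot u=-Hu$ with $u(0)=v_0$ satisfies $|u|\le|v_0|$ as well. But $\langle u,v\rangle=|v_0|^2$ is constant, which forces $u=v$. Differentiating at $0$ gives $H(0)v_0=0$, and we conclude by Lemma~\ref{l:tensors}.
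\end{proof}

\begin{thm}\label{t:KS}
For any $G$, there is a $G_c\times\R_{>0}$-equivariant homeomorphism of $\fg'$ that preserves each adjoint orbit, is real analytic on it, and conjugates $\eta$ into $-\theta$. It restricts to a $K_c\times\R_{>0}$-equivariant homeomorphism
\[
\fg_\R'\simeq\fp',\qquad x\mapsto\tfrac12\big(x+x^*-iH(x)\big),
\]
which maps each $G_\R$-orbit onto a $K$-orbit by a real analytic isomorphism. On nilpotent orbits it induces the Kostant--Sekiguchi bijection.
\end{thm}

\begin{proof}
Choose a faithful representation $W$. By \eqref{e:r} and Proposition~\ref{p:lie}, $r_\phi$ preserves $\fg'$. Applying the proposition to $W$ together with a second representation shows that $r_\phi$ commutes with all representations. So it is independent of $W$, and it is functorial in the sense of Theorem~\ref{t:rotation}(2). In particular it is $G_c$-equivariant. As in Proposition~\ref{p:symmetry}, we deduce $\eta r_\phi=r_{-\phi}\eta$. Since $r_\pi=-\delta$, we get
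\[
r_{\pi/2}\,\eta\,r_{\pi/2}^{-1}=r_\pi\eta=-\theta.
\]

The subalgebra $\fg$ has a $G$-stable complement in $\mathfrak{gl}(W)$, so $[\mathfrak{gl}(W),x]\cap\fg=[\fg,x]$ for $x\in\fg$. Hence the adjoint orbits of $G$ are the connected components of the intersections of $\fg$ with conjugacy classes. By continuity in $\phi$, each adjoint orbit $O\subset\fg'$ is preserved by $r_\phi$. The same tangent space argument shows that the components of $O\cap\fg_\R$ and of $O\cap\fp$ are the orbits of the neutral components of $G_\R$ and of $K$. The group $K_c$ meets every component of both groups. So $r_{\pi/2}$ matches $G_\R$-orbits with $K$-orbits.

Let $e,h,f$ be the standard basis of $\mathfrak{sl}_2$. Every nilpotent $G_\R$-orbit contains $\varphi(e)$ for a homomorphism $\varphi:\SL_2\to G$ taking $\SL_2(\R)$ to $G_\R$ and $\SU(2)$ to $G_c$. The Kostant--Sekiguchi bijection sends this orbit to that of $\varphi(\frac12(e+f+ih))$; see \cite[Chapter 9]{CM}. For $x=e$ we may use the datum with $e_1=e_2=0$, $V_1=\C$, $A_1=(0\ \ 1)$ and $B_1=(1\ \ 0)^t$. Then $H(e)=-h$, so $r_{\pi/2}e=\frac12(e+f+ih)$. The last assertion now follows from functoriality.
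\end{proof}

\begin{remark}
Negative scalars cannot be added to the equivariance in Theorem~\ref{t:KS}. For $\SL_2(\R)$, multiplication by $-1$ exchanges the two nonzero real nilpotent orbits, but preserves each nilpotent $K$-orbit in $\fp$.
\end{remark}

\end{document}
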